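\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Loc}{Loc}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
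\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\title{No-gaps delocalization at the Gaussian scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n\times n$ random matrices of norm $O(\sqrt n)$ whose entries are independent, except that $A_{ij}$ may depend on $A_{ji}$. If the entries are centered and non-degenerate with bounded fourth moments, then with high probability every unit eigenvector has norm at least $c(m/n)^{3/2}$ on every set of $m\ge\log n$ coordinates. For genuinely complex entries the bound is $cm/n$. Both bounds are optimal up to the value of $c$. The result covers Wigner matrices, and for i.i.d.\ matrices it proves a conjecture of Lytova and Tikhomirov. With no assumption on means or moments, we lower the exponent $6$ of Rudelson and Vershynin to $5/2$, and to $2$ up to a logarithmic factor when $m\gg\sqrt{n\log n}$.
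\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A unit eigenvector of the Gaussian Orthogonal or Unitary Ensemble (GOE, GUE) is a uniform random point of the real or complex sphere. Much work has gone into showing that eigenvectors of other random matrices resemble such a point. Their largest coordinates are well understood, see \cite{ESY,BL} for Wigner matrices and \cite{RVsup} for matrices with independent entries. For Wigner matrices, finitely many coordinates are also known to be jointly Gaussian in the limit \cite{BY,BL2}. This paper is about the smallest coordinates.

\subsection{No-gaps delocalization}

Let $v$ be uniform on the sphere. Its $m$ smallest coordinates have Euclidean norm of order $\e^{3/2}$ in the real case and $\e$ in the complex case. Here and throughout,
$$
\e=m/n .
$$
Lower bounds of this type that hold for all eigenvectors of a random matrix are known as {\em no-gaps delocalization}. The notion is due to Rudelson and Vershynin \cite{RV}. They proved the bound $c\e^6$ for a broad class that contains the i.i.d., symmetric and skew-symmetric ensembles. For discrete entries, their theorem is informative when $m\gtrsim n^{6/7}$.

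For centered subgaussian i.i.d.\ matrices, Luh and O'Rourke \cite{LO} obtained $c\e^2$ for the real eigenvectors of real matrices and $c\e^{3/2}$ for complex matrices, when $m\ge\log^2n$. In the same two settings, Lytova and Tikhomirov \cite{LT} reached $\e^{3/2}/\log^Cn$ and $\e/\log^Cn$ for $m\ge\log^Cn$. They conjectured that these bounds hold without the logarithmic factors for all $m\ge C\log n$ \cite[Section~1.1]{LT}.

Less is known when $A_{ij}$ and $A_{ji}$ are dependent. Song and Wang \cite{SW} improved the result of \cite{RV} for subgaussian symmetric matrices. Like \cite{RV,LO}, they pass through the least singular value of a submatrix. As explained in \cite[Section~1.2]{LT}, this reduction stops at the exponent $2$ already for real Gaussian i.i.d.\ matrices. For one eigenvector of a Wigner matrix and constant $\e$, the limit of the smallest mass is known \cite{OVW}, with a rate of convergence at the spectral edge \cite{BBS}.

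We obtain the Gaussian bounds, up to constant factors, for all eigenvectors at once and under the following dependence structure.

\begin{assumption}[Independent pairs]\label{A pairs}
$A$ is an $n\times n$ random matrix with real or complex entries, and the pairs $(A_{ij},A_{ji})$, $1\le i\le j\le n$, are independent.
\end{assumption}

As in \cite{RV}, we work on the event $\BB_{A,M}=\{\|A\|\le M\sqrt n\}$. We write
$$
\Loc(A,m,\delta)=\big\{\exists\text{ unit eigenvector $v$ of $A$},\ \exists I\subset[n],\ |I|=m:\ \|v_I\|_2\le\delta\big\}.
$$

\subsection{Main results}

\begin{assumption}[Centered entries]\label{A centered}
For all $i\ne j$ we have $\E A_{ij}=0$, $\E|A_{ij}|^2\ge1$ and $\E|A_{ij}|^4\le K$. We call $A$ {\em genuinely complex} if also $\E(\re\omega A_{ij})^2\ge1/2$ for all $i\ne j$ and $|\omega|=1$. We set $\beta=2$ in that case, and $\beta=1$ otherwise.
\end{assumption}

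The entries may be discrete and need not be identically distributed. Nothing is assumed about the diagonal.

\begin{theorem}[Delocalization: centered entries]\label{thm centered}
Let $A$ satisfy Assumptions \ref{A pairs} and \ref{A centered}, and let $M,a\ge1$. Then for all $1\le m\le n$ and $t\ge n^{-a}$,
$$
\P\big\{\Loc(A,m,t\,\e^{1/2+1/\beta})\text{ and }\BB_{A,M}\big\}\le n^C(Ct)^{\beta m}+2e^{-cn}.
$$
Here $C,c>0$ depend only on $K$, $M$ and $a$.
\end{theorem}

The scale $\e^{1/2+1/\beta}$ and the power $\beta m$ are attained by the GOE and the GUE, see Section~\ref{s optimal}. Taking $a=2$ and $t=n^{-C_1/m}/(eC)$ with $C_1=C+D+1$, and summing over $m$, we get the following.

\begin{corollary}[All sets at once]\label{cor}
Let $A$ be as in Theorem~\ref{thm centered}, let $D>0$, and let $n$ be large. With probability at least $\P(\BB_{A,M})-n^{-D}$, every eigenvector $v$ of $A$ satisfies
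$$
\|v_I\|_2\ge c\,n^{-C_1/|I|}\Big(\frac{|I|}{n}\Big)^{1/2+1/\beta}\|v\|_2
\quad\text{for all } I\subset[n],\ |I|\ge C_1 .
$$
Here $c,C_1>0$ depend only on $K$, $M$ and $D$.
\end{corollary}

The factor $n^{-C_1/|I|}$ is bounded below for $|I|\ge\log n$. So for $m\ge\log n$, the $m$-th smallest coordinate of every unit eigenvector has modulus at least $cm/n^{3/2}$, and at least $c\sqrt m/n$ if $\beta=2$. For centered subgaussian entries and a suitable $M$, the event $\BB_{A,M}$ has probability at least $1-e^{-n}$. Hence Corollary~\ref{cor} contains both parts of the conjecture of Lytova and Tikhomirov. It also covers the non-real eigenvectors of real matrices. Under Assumption~\ref{A centered} alone, the off-diagonal part of $A$ has expected norm $O(\sqrt n)$ by \cite{Latala}.

Our second theorem needs neither means nor moments.

\begin{assumption}[General entries]\label{A general}
For all $i\ne j$ we have $\P\{1/K\le|A_{ij}-A_{ij}'|\le K\}\ge1/K$, where $A'$ is an independent copy of $A$. Under this assumption we set $\beta=1$.
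\end{assumption}

\begin{theorem}[Delocalization: general entries]\label{thm general}
Let $A$ satisfy Assumptions \ref{A pairs} and \ref{A general}, let $M,a\ge1$ and $1\le m\le n$. Then
$$
\P\big\{\Loc(A,m,\delta)\text{ and }\BB_{A,M}\big\}\le n^C(Ct)^m+2e^{-cn}
$$
in each of the following cases:
\begin{enumerate}[(i)]
\item $\delta=t\,\e^{5/2}$ and $t\ge n^{-a}$;
\item $\delta=t\,\e^2/\sqrt{\log(e/(t\e))}$ and $\sqrt{n\log n}/m\le t\le1$.
\end{enumerate}
Here $C,c>0$ depend only on $K$, $M$ and $a$.
\end{theorem}

Assumption~\ref{A general} is weaker than the distributional assumption of \cite[Theorem~1.5]{RV}, and that theorem follows from (i) by taking $t$ equal to its parameter $s$.

\begin{remark}[Means of bounded rank]\label{rem rank}
We prove both theorems in a slightly stronger form. Let $F$ be any fixed matrix of rank at most $a$. The same bounds hold for the eigenvectors of $A+F$ whose eigenvalues satisfy $|\lambda|\le M\sqrt n$. In particular, the bound $c\e^{3/2}$ applies to all non-leading eigenvectors of the adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(n,q)$ with fixed $q\in(0,1)$.
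\end{remark}

\begin{remark}[What remains open]
We do not know whether the exponent $3/2$ holds under Assumption~\ref{A general}, which allows an arbitrary deterministic shift of norm $O(\sqrt n)$. Nor do we determine the best power of $n$ in Theorem~\ref{thm centered}. That power affects the order of the bound in Corollary~\ref{cor} only for $|I|=o(\log n)$.
\end{remark}

\section{Outline of the argument}

\subsection{Using the rows indexed by the gap}

Following \cite{RV}, we discretize the eigenvalue $\lambda$, set $H=A-\lambda$, and take a union bound over the sets $I$. To pay for this union bound, we show that $H$ has an approximate null vector $v$ with $\|v_I\|_2\le\eta\sqrt\e$ with probability at most $n^C(C\eta)^{\beta m}$. We then take $\eta=t\e^{1/\beta}$.

For such a vector, $v_{I^c}$ is nearly annihilated by the minor $B=H_{I^c\times I^c}$. So it lies in an ellipsoid determined by $B$; ellipsoids are also central in \cite{LT}. For a fixed point of this ellipsoid, the $m$ equations indexed by $I$ should hold up to $\eta$ with probability $(C\eta)^{\beta m}$. The task is to range over the ellipsoid at a cost of only $n^CC^m$.

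We do this by sampling a point from a Gaussian measure, in the spirit of the Kac--Rice formula. The cost is then a ratio of determinants. Its expectation can be bounded one row at a time, and this is why four moments suffice.

\subsection{Three difficulties}

\subsubsection{Small singular values} The cost is large if $B$ has many small singular values. Overcrowding estimates that rule this out were proved by Nguyen \cite{Nguyen} for i.i.d.\ and symmetric matrices. We need a version for independent pairs with no logarithmic loss. We derive it from an exterior-power form of the negative second moment identity of \cite{TV}.

\subsubsection{Dependence between rows and columns} The columns indexed by $I$ depend on the rows we wish to use. We remove their random part by a small correction of $v$. This produces a quadratic error whose mean involves the diagonal of a regularized inverse of $B$. We control that diagonal by an analogue of the $\ell_2$ bound for solutions of the Dyson equation \cite{AEK}. We also need a small ball bound and a large deviation bound to hold jointly, a need met in \cite{CJMS} by negative correlation inequalities. Here it is enough to base the two bounds on disjoint sets of columns.

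\subsubsection{Discrete entries} For small $\eta$, the vector $v$ must be free of arithmetic structure. We measure structure by the area of level sets, as in the method of Hal\'asz \cite{Halasz}. The sumset and duality steps are adapted from inverse Littlewood--Offord theory \cite{NV}. The averaging over the laws of the entries follows \cite{LTV}, and the use of a thin independent block follows \cite{Vsym,RV}.

\subsection{Organization of the argument}

Section~\ref{s prelim} collects the tools. Section~\ref{s reduction} reduces both theorems to a fixed linear system, and Section~\ref{s structure} shows that its approximate solutions are unstructured. Section~\ref{s minor} studies the minor $B$, and Section~\ref{s sampling} contains the sampling lemma. The theorems are proved in Sections \ref{s centered} and \ref{s general}, and optimality in Section~\ref{s optimal}.

\section{Notation and preliminaries}\label{s prelim}

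Constants $C,c,C_1,\dots$ are positive and depend only on $K$, $M$ and $a$. We assume that $n$ exceeds a large constant, since otherwise the term $2e^{-cn}$ makes the theorems trivial. The vector $v_I$ agrees with $v$ on $I$ and vanishes elsewhere. The orthogonal projection onto a subspace $E$ is $\pi_E$. We write $\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_*$ for the operator, Hilbert--Schmidt and nuclear norms, and recall that $\sum_j|Q_{jj}|\le\|Q\|_*$.

By Assumption~\ref{A pairs}, for every $J\subset[n]$ the block $A_{J^c\times J}$ has independent entries and is independent of $A_{J^c\times J^c}$.

\subsection{Concentration function}

For a random vector $Z$, let $\LL(Z,r)=\sup_u\P\{\|Z-u\|_2\le r\}$. Esseen's inequality (see \cite[Section~7.2]{RV}) states that for $Z\in\R^d$,
\begin{equation}\label{esseen}
\LL(Z,r\sqrt d)\le(Cr)^d\int_{\|\theta\|_2\le\sqrt d/r}\big|\E e^{2\pi\ii\langle\theta,Z\rangle}\big|\,d\theta .
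\end{equation}
In particular, a complex random variable satisfies
\begin{equation}\label{esseen2}
\LL(Z,r)\le Cr^2\int_{|\theta|\le1/r}\big|\E e^{2\pi\ii\re(\theta Z)}\big|\,d\theta .
\end{equation}

\begin{lemma}[Tensorization]\label{tensor}
If $Z\in\C^d$ has independent coordinates and $L\ge1$, then $\LL(Z,Lr\sqrt d)\le(CL^2)^d\prod_i\LL(Z_i,r)$.
\end{lemma}

\begin{proof}
By Markov's inequality, $\P\{\|Z-u\|_2\le Lr\sqrt d\}\le e^d\prod_i\E\exp(-|Z_i-u_i|^2/(Lr)^2)$. Tiling the plane by squares of side $r$ bounds the $i$-th expectation by $CL^2\LL(Z_i,r)$.
\end{proof}

\subsection{Characteristic functions of the entries}

\begin{lemma}[Non-degenerate part]\label{measures}
Under Assumption \ref{A centered} or \ref{A general}, there are constants $p\le1\le K_0$ and probability measures $\mu_{ij}$, $i\ne j$, on $\{1/K_0\le|\xi|\le K_0\}$ such that the law of $A_{ij}-A'_{ij}$ dominates $p\mu_{ij}$.

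Under Assumption~\ref{A centered}, this remains true when both copies are conditioned on the event $\max(|A_{ij}|,|A_{ji}|)\le K_1$, for any $K_1\ge K_0$. If $\beta=2$, then $\int(\re\omega\xi)^2d\mu_{ij}\ge1/2$ for all $|\omega|=1$.
\end{lemma}

\begin{proof}
Under Assumption~\ref{A general} the claim is immediate. Under Assumption~\ref{A centered}, put $\xi=A_{ij}-A_{ij}'$. Let $\Omega$ be the event that $|\xi|\ge1/K_0$ and that $A_{ij},A_{ji},A'_{ij},A'_{ji}$ have modulus at most $K_0/2$. By the Cauchy--Schwarz and Markov inequalities, $\E|\xi|^2\one_{\Omega^c}\le(1+32K)/K_0^2$, which is at most $1/2$ for large $K_0$. Since $\E|\xi|^2\ge2$, we get $\P(\Omega)\ge p:=K_0^{-2}$. Let $\mu_{ij}$ be the law of $\xi$ given $\Omega$. The second claim holds because $\Omega$ is contained in the conditioning event. The third holds because $\E(\re\omega\xi)^2\ge1$ when $\beta=2$.
\end{proof}

For $\zeta\in\C$, $z\in\C^n$ and $i\notin J\subset[n]$, define
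$$
f_{ij}(\zeta)=\int\dist(\re(\xi\zeta),\Z)^2\,d\mu_{ij}(\xi),
\qquad
N_{i,J}(z)=\Big(\sum_{j\in J}f_{ij}(z_j)\Big)^{1/2}.
$$
The function $N_{i,J}$ is even and subadditive, and $N_{i,J}(z)\le K_0\|z\|_2$. We shall use that $8\dist(x,\Z)^2\le1-\cos2\pi x\le20\dist(x,\Z)^2$. By symmetrization, the lower bound gives
\begin{equation}\label{cf}
\big|\E e^{2\pi\ii\re(\zeta A_{ij})}\big|\le e^{-4pf_{ij}(\zeta)},
\end{equation}
and the same holds for the conditioned entries of Lemma~\ref{measures}. If $|\zeta|\le1/(2K_0)$, then
\begin{equation}\label{local}
f_{ij}(\zeta)=\int(\re\xi\zeta)^2d\mu_{ij}(\xi)
\quad\text{and}\quad
f_{ij}(\zeta)+f_{ij}(\ii\zeta)\ge|\zeta|^2/K_0^2 .
\end{equation}

\begin{lemma}[Linear images]\label{HW}
Let $Y$ have independent coordinates with $\P\{1/K_0\le|Y_j-Y_j'|\le K_0\}\ge p$, where $Y'$ is an independent copy of $Y$. If $\|Q\|\le1$, then
$$
\P\{\|QY\|_2\le c\|Q\|_\HS\}\le2\exp(-c\|Q\|_\HS^2).
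$$
\end{lemma}

\begin{proof}
The square of this probability is at most $\P\{\|Q\bar Y\|_2\le2c\|Q\|_\HS\}$, where $\bar Y=Y-Y'$. The law of $\bar Y$ does not change if we multiply its coordinates by independent uniform signs. Let $J=\{j:1/K_0\le|\bar Y_j|\le K_0\}$. By Chernoff's inequality, $\sum_{j\in J}\|Qe_j\|_2^2\ge\frac p2\|Q\|_\HS^2$ except with probability $\exp(-p\|Q\|_\HS^2/8)$. Condition on such $\bar Y$ and on the signs outside $J$. By \cite[Corollary~2.4]{RVHW}, a real matrix $D$ and a vector $s$ of independent uniform signs satisfy
$$
\P\{\|Ds-u\|_2<\tfrac12\|D\|_\HS\}\le2\exp(-c\|D\|_\HS^2/\|D\|^2)\quad\text{for all }u.
$$
Apply this to the matrix whose columns are $\bar Y_jQe_j$, $j\in J$, viewed as real vectors.
\end{proof}

\subsection{Adding a row and a column}

For a square matrix $T$, define
$$
P(T)=(1+T^*T)^{-1},\quad\tilde P(T)=(1+TT^*)^{-1},\quad G(T)=T^*\tilde P(T),\quad
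\Phi(T)=\tr P(T)+\sum_j|G(T)_{jj}| .
$$
We omit the argument when it is clear. The three matrices have norm at most $1$, and
\begin{equation}\label{PG}
TG=1-\tilde P,\qquad G^*G\le\tilde P,\qquad\|G\|_\HS^2\le\tr\tilde P=\tr P .
\end{equation}

\begin{lemma}[Bordering]\label{schur}
Let $T_+=\begin{pmatrix}T&x\\y^*&z\end{pmatrix}$ with $z\in\C$, and let $j$ be the new index. Write $P,\tilde P,G$ for the matrices associated with $T$. Then
$$
d:=\frac{\det(1+T_+^*T_+)}{\det(1+T^*T)}=(1+x^*\tilde Px)(1+y^*Py)+|z-y^*Gx|^2,
\qquad
|G(T_+)_{jj}|^2\le\frac{P(T_+)_{jj}}{1+y^*Py}.
$$
Moreover, $|\tr P(T_+)-\tr P|\le4$ and $|\Phi(T_+)-\Phi(T)|\le8$.
\end{lemma}

\begin{proof}
The matrix $\mathcal T=\begin{pmatrix}1&-T^*\\T&1\end{pmatrix}$ has determinant $\det(1+T^*T)$. Its inverse is $\begin{pmatrix}P&G\\-G^*&\tilde P\end{pmatrix}$ and has norm at most $1$. Define $\mathcal T_+$ in the same way. With $g=z-y^*Gx$, the Schur complement of $\mathcal T$ in $\mathcal T_+$ is
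$$
\begin{pmatrix}1+x^*\tilde Px&-\bar g\\g&1+y^*Py\end{pmatrix}.
$$
Taking its determinant gives the formula for $d$. Inverting it gives $P(T_+)_{jj}=(1+y^*Py)/d$ and $|G(T_+)_{jj}|^2=|g|^2/d^2\le1/d$. Finally, $\mathcal T_+^{-1}-(\mathcal T^{-1}\oplus0)$ has rank at most $2$ and norm at most $2$. So each of its blocks has nuclear norm at most $4$.
\end{proof}

\section{Reduction of delocalization to a fixed linear system}\label{s reduction}

\subsection{Fixing the eigenvalue}

Put $b=a+2$ and $\tau=n^{-b}$. Let $F$ be as in Remark~\ref{rem rank}; the theorems as stated correspond to $F=0$. Suppose that $\BB_{A,M}$ holds and $(A+F)v=\lambda v$, where $\|v\|_2=1$ and $|\lambda|\le M\sqrt n$. Then $(A-\lambda)v$ lies in the range of $F$ and has norm at most $2M\sqrt n$. We approximate $\lambda$ and this vector within $\tau/2$ by points $\lambda_0$ and $w$ of fixed nets, which have at most $n^C$ elements.

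A factor $n^C$ does not change the form of our bounds. So we fix $\lambda_0$ and $w$, and set
$$
H=A-\lambda_0,\qquad\VV=\{v\in\C^n:\ \|v\|_2=1,\ \|Hv-w\|_2\le\tau\}.
$$
We double $M$ and let $\BB=\{\|H\|\le M\sqrt n\}$. We also condition on the diagonal of $H$, and may assume that $|H_{ii}|\le M\sqrt n$ for all $i$. Let $\delta=\delta(m,t)$ be the threshold in the relevant theorem. It remains to prove that
\begin{equation}\label{goal}
\P\big\{\BB\text{ and }\exists v\in\VV,\ \exists I,\ |I|=m:\ \|v_I\|_2\le\delta\big\}\le n^C(Ct)^{\beta m}+2e^{-cn}.
\end{equation}

We may assume that $t$ is below a small constant, since otherwise \eqref{goal} is trivial for large $C$. We may also assume that $m\le m_0:=\lfloor\kappa n/4\rfloor$, where $\kappa$ is the constant defined in \eqref{kappa} below. Indeed, for $m>m_0$ we have $\delta(m,t)\le\delta(m_0,t')$ with $t'=(m/m_0)^{5/2}t$, and the bound for $(m_0,t')$ is exponentially small in $n$.

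\subsection{Approximate solutions are spread}

The next lemma is a form of the standard incompressibility argument \cite{RVsquare,RV}. Call a coordinate $v_j$ {\em typical} if $c_0\le\sqrt n|v_j|\le1/c_0$. Call a unit vector {\em spread} if it has at least $c_0n$ typical coordinates, and call a subspace spread if all its unit vectors are.

\begin{lemma}[Spread vectors]\label{spread}
There is a constant $c_0<1/2$ such that on $\BB$, outside an event of probability $e^{-cn}$, the following holds. Every $v\in\VV$ is spread, and so is every unit vector orthogonal to all but at most $c_0n$ columns of $H$.
\end{lemma}

\begin{proof}
Fix a unit vector $z$, and let $J$ index its $\lceil n/2\rceil$ largest coordinates. Given $H_{J^c\times J^c}$, the variables $Z_i=(Hz-w)_i$, $i\notin J$, are independent. By \eqref{cf} and \eqref{local}, the characteristic function of $Z_i$ has modulus at most $1-c$ at one of the points $1/(2K_0)$, $\ii/(2K_0)$. This forces $\LL(Z_i,c')\le1-c'$. By Chernoff's inequality, with probability at least $1-e^{-c_1n}$, at least $2c_1n$ of the $Z_i$ have modulus at least $c_1$. In that case
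$$
\|(Hz-w)_S\|_2\ge c_1^{3/2}\sqrt n\quad\text{whenever }|S|\ge(1-c_1)n .
$$

A unit vector that is not spread lies within $c_0$ of a vector with at most $2c_0n$ nonzero coordinates. So these vectors have a $4c_0$-net of size $\exp(Cc_0\log(1/c_0)n)$. For small $c_0$, a union bound and the event $\BB$ extend the last display, with half the constant, to all of them. This proves the first claim. The second follows from the same argument for $H^*$ and $w=0$.
\end{proof}

\begin{lemma}[Projections onto spread subspaces]\label{proj}
Let $z\ne0$ be a fixed vector supported on $J$, and let $E$ be a fixed spread subspace of dimension $d$ supported on $J^c$. Then for all $r\ge0$,
$$
\LL\big(\pi_EHz,\ r\sqrt d\,\|z\|_2\big)\le\Big(Cr+C\sqrt{\frac dn}\,\frac{\|z\|_\infty}{\|z\|_2}\Big)^d .
$$
\end{lemma}

\begin{proof}
Assume $\|z\|_2=1$. Let $Z=\pi_EHz$, let $Z'$ be an independent copy, and put $W=Z+\ii Z'$. As in \cite[Section~5.3]{RV}, the triangle inequality gives $\LL(Z,s)^2\le\LL(W,2s)$. By \eqref{cf}, the characteristic function of $W$ at $\theta\in E$ has modulus at most
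$$
\exp\Big(-4p\sum_{i\notin J,\,j\in J}\big[f_{ij}(\bar\theta_iz_j)+f_{ij}(\ii\bar\theta_iz_j)\big]\Big).
$$
Suppose $\|\theta\|_2\le c\sqrt n/\|z\|_\infty$. Then \eqref{local} applies to the typical coordinates of $\theta/\|\theta\|_2$, and the last expression is at most $\exp(-c\|\theta\|_2^2)$. Now \eqref{esseen} in real dimension $2d$ gives $\LL(W,2r\sqrt d)\le(Cr)^{2d}$ for $r\ge C\sqrt{d/n}\,\|z\|_\infty$. Smaller $r$ are covered by monotonicity.
\end{proof}

\section{Approximate solutions are unstructured}\label{s structure}

Set
\begin{equation}\label{kappa}
\kappa=\min\Big(\frac{c_0}2,\frac1{140\,b}\Big).
\end{equation}
Call a pair $(i,J)$ {\em admissible} if $i\notin J$ and $|J|\ge(1-\kappa)n$. For a unit vector $v$, consider the level sets
$$
\Theta_{i,J}(s,R)=\{\theta\in\C:\ |\theta|\le R,\ N_{i,J}(\theta v)\le s\}.
$$
The area of a planar set $\Theta$ is denoted by $|\Theta|$. The constant $C_*$ below is chosen in Lemma~\ref{growth}.

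\begin{definition}[Unstructured vectors]
A unit vector $v$ is {\em regular at scale $R$} if
$$
|\Theta_{i,J}(s,R)|\le C_*s^2R^{2-\beta}\quad\text{for all admissible $(i,J)$ and all }1\le s\le\log n .
$$
It is {\em unstructured} if it is regular at all dyadic scales $1\le R\le2n^b$.
\end{definition}

This property depends on the measures $\mu_{ij}$ but not on the realization of $H$. Together with \eqref{esseen2} and \eqref{cf}, the next lemma turns it into small ball bounds.

\begin{lemma}[Esseen integral]\label{integral}
Let $\tau\le r\le1$, let $v$ be regular at the dyadic scale $R\in[1/r,2/r)$, and let $\|z-v\|_2\le r$. Then for every admissible $(i,J)$ and every constant $q>0$,
$$
r^2\int_{|\theta|\le1/r}\exp\big(-qN_{i,J}(\theta z)^2\big)\,d\theta\le C(q)\,r^\beta .
$$
\end{lemma}

\begin{proof}
On the domain of integration, subadditivity gives $N_{i,J}(\theta z)^2\ge\frac12N_{i,J}(\theta v)^2-K_0^2$. Splitting the domain according to the integer part of $N_{i,J}(\theta v)$, we bound the left side by
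$$
C(q)\Big(r^\beta\sum_{s\ge1}s^2e^{-q(s-1)^2/2}+e^{-q(\log n-1)^2/2}\Big).
$$
The last exponential is at most $C(q)\tau^2\le C(q)r^\beta$.
\end{proof}

\begin{theorem}[Absence of structure]\label{structure}
On $\BB$, outside an event of probability $e^{-n}$, every spread vector in $\VV$ is unstructured.
\end{theorem}

In the rest of this section, $k=\lceil n^{2/5}\rceil$, and $k\Theta$ denotes the $k$-fold sumset $\Theta+\dots+\Theta$.

\subsection{Step 1: growth of an irregular level set}

\begin{lemma}[Cubic growth]\label{growth}
If $C_*$ is large enough, the following holds. Let $v$ be spread and not regular at a scale $R\ge1$. Then $R\ge c\sqrt n$, and there are an admissible pair $(i,J)$ and a compact set $S\subset\{|\theta|\le3kR\}$ such that
$$
|S|\ge k^3R^{2-\beta}\quad\text{and}\quad N_{i,J}(\theta v)\le Ck\log n\ \text{ for all }\theta\in S .
$$
\end{lemma}

\begin{proof}
Let $\Theta=\Theta_{i,J}(s,R)$ violate regularity. The set $J$ contains at least $c_0n/2$ typical coordinates of $v$. Put $c_2=c_0/(2K_0)$. By \eqref{local},
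$$
N_{i,J}(\theta v)\ge c|\theta|\quad\text{for all }\theta\in\Pi,\ |\theta|\le c_2\sqrt n .
$$
Here $\Pi$ is one of the lines $\R$, $\ii\R$ if $\beta=1$. If $\beta=2$, we can take $\Pi=\C$ by Lemma~\ref{measures}. Consequently, two points of $\Theta$ in the same coset of $\Pi$ are either within $Cs$ of each other or more than $c_2\sqrt n$ apart.

Call a set {\em separated} if its points are more than $c_2\sqrt n$ apart. Let $\Gamma$ be a largest separated subset of $\Theta$ that lies in a single coset, and let $g$ be its cardinality. Then every coset meets $\Theta$ in a set of $\beta$-dimensional measure at most $C_2s^2g$. We choose $C_*=2C_2$ and put
$$
S=k\Theta+k\Gamma+\{|\theta|\le k\}.
$$
The bounds on $|\theta|$ and on $N_{i,J}(\theta v)$ for $\theta\in S$ follow from subadditivity.

Let $\beta=2$. Then $|\Theta|\le C_2s^2g$, so $g\ge2$. Hence $k\Gamma$ contains a separated progression of $k$ points. Since $2k<c_2\sqrt n$, the set $S$ contains $k$ disjoint discs of radius $k$, and $|S|\ge k^3$.

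Let $\beta=1$, and let $\ell\le2R$ be the length of the projection of $\Theta$ onto $\Pi^\perp$. Then $|\Theta|\le C_2s^2g\ell$, so $g\ell>2R$ and $g\ge2$. The set $k\Gamma$ contains $k(g-1)+1\ge kg/2$ separated points. To list them, start from $k$ copies of the first point of $\Gamma$ and move one summand at a time to the next point. So every coset that meets $k\Theta+k\Gamma$ meets $S$ in length at least $k^2g$. By the Brunn--Minkowski inequality on the line, the projection of $k\Theta+k\Gamma$ onto $\Pi^\perp$ has length at least $k\ell$. Thus $|S|\ge k^3g\ell\ge k^3R$.

In both cases $g\ge2$, which implies $2R>c_2\sqrt n$.
\end{proof}

\subsection{Step 2: few possible values for the coordinates}

Let $c\sqrt n\le R\le2n^b$, and consider the grid
$$
\mathcal Z=\{\zeta\in(200kR)^{-1}\Z[\ii]:\ |\zeta|\le K_0+1\}.
$$
For $|\zeta|\le K_0$, let $[\zeta]$ be a nearest point of $\mathcal Z$.

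\begin{lemma}[Dual sets]\label{dual}
There is a family $\mathfrak S_R$ of at most $2^n$ subsets of $\mathcal Z$, each of cardinality at most $CR^\beta/k$, with the following property. Let $v$ and $i$ be as in Lemma~\ref{growth}. Let $\xi_j$, $j\ne i$, be independent with laws $\mu_{ij}$, and put $\xi_i=1$. Then with probability at least $1/2$,
\begin{equation}\label{coded}
\text{some }\Sigma\in\mathfrak S_R\text{ contains }[\xi_jv_j]\text{ for all but at most }2\kappa n\text{ indices }j.
\end{equation}
\end{lemma}

\begin{proof}
Let $l=\lceil\log^2n\rceil$. For points $\theta_1,\dots,\theta_l\in n^{-1}\Z[\ii]$ of modulus at most $4kR$, form the set
\begin{equation}\label{Sigma}
\Sigma=\Big\{\zeta\in\mathcal Z:\ \frac1l\sum_{u=1}^l\cos\big(2\pi\re(\theta_u\zeta)\big)\ge0.6\Big\}.
\end{equation}
There are at most $\exp(C\log^3n)\le2^n$ such sets. Let $\mathfrak S_R$ consist of those with at most $CR^\beta/k$ elements.

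Take $S$ and $J$ from Lemma~\ref{growth}, and define $\psi(\zeta)=|S|^{-1}\int_S\cos(2\pi\re(\theta\zeta))\,d\theta$. This function is $6\pi kR$-Lipschitz, so it changes by less than $0.1$ within one grid step. Plancherel's identity gives $\int\psi^2\le1/|S|$. Hence $\psi\ge0.4$ at no more than $C(kR)^2/|S|\le CR^\beta/k$ grid points.

Choose $\theta_1,\dots,\theta_l$ independently and uniformly in $S$. By Hoeffding's inequality and a union bound over the at most $n^C$ points of $\mathcal Z$, for some choice the average in \eqref{Sigma} is within $0.1$ of $\psi$ on all of $\mathcal Z$. Rounding the $\theta_u$ to $n^{-1}\Z[\ii]$ adds an error below $0.1$. The resulting set $\Sigma$ contains all grid points with $\psi\ge0.8$ and only points with $\psi\ge0.4$. In particular $\Sigma\in\mathfrak S_R$.

Finally,
$$
\E\sum_{j\in J}\big(1-\psi(\xi_jv_j)\big)\le20\sup_{\theta\in S}N_{i,J}(\theta v)^2\le Ck^2\log^2n=o(n).
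$$
By Markov's inequality, with probability at least $1/2$ we have $\psi(\xi_jv_j)\ge0.9$ for all but $\kappa n$ indices $j\in J$. For these indices $[\xi_jv_j]\in\Sigma$.
\end{proof}

\subsection{Step 3: proof of Theorem~\ref{structure}}

For a dyadic $R\in[c\sqrt n,2n^b]$ and a sequence $\xi$ with $1/K_0\le|\xi_j|\le K_0$, let $\WW(R,\xi)$ be the set of unit vectors that satisfy \eqref{coded} and are regular at all dyadic scales in $[1,R)$. If a spread vector is not unstructured, we apply Lemma~\ref{dual} at its first irregular scale, with $\xi$ independent of $H$. By Fubini's theorem and a union bound over $R$ and $i$, it suffices to show for fixed $R$ and $\xi$ that
\begin{equation}\label{W goal}
\P\{\BB\text{ and }\VV\cap\WW(R,\xi)\ne\emptyset\}\le(Cn^{-1/10})^n .
\end{equation}

Put $r=K_0\sqrt n/(kR)$. Then $\tau\le r\le1$ and $2/r<R$. Two vectors with the same sequence $([\xi_jv_j])_j$ are within $r$ of each other. Counting the choices of $\Sigma$, of the exceptional indices and of the grid points, we find an $r$-net of $\WW(R,\xi)$, contained in this set, of cardinality at most
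\begin{equation}\label{net}
4^n(CR^\beta/k)^n(CkR)^{4\kappa n}.
\end{equation}
On the event in \eqref{W goal}, some point $z$ of the net satisfies $\|Hz-w\|_2\le2Mr\sqrt n$.

Fix $z$ in the net. Let $J_0$ contain each index independently with probability $\kappa$, and set
$$
\rho_i=r^2\int_{|\theta|\le1/r}\exp\big(-4pN_{i,J_0\setminus\{i\}}(\theta z)^2\big)\,d\theta .
$$
Since $4pf_{ij}\le1$, the expectation of the integrand is at most $\exp(-2\kappa pN_{i,[n]\setminus\{i\}}(\theta z)^2)$. So $\E\rho_i\le Cr^\beta$ by Lemma~\ref{integral}. By Markov's inequality, we can fix $J_0$ with $|J_0|\le3\kappa n$ and $\sum_i\rho_i\le Cnr^\beta$.

Given $H_{J_0^c\times J_0^c}$, the variables $(Hz)_i$, $i\notin J_0$, are independent, and $\LL((Hz)_i,r)\le C\rho_i$ by \eqref{esseen2}. Lemma~\ref{tensor} and the inequality of arithmetic and geometric means yield
$$
\P\{\|Hz-w\|_2\le2Mr\sqrt n\}\le C^nr^{\beta(1-3\kappa)n}.
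$$
We multiply this by \eqref{net}. Since
$$
(Rr)^\beta/k\le Cn/k^3\le Cn^{-1/5}
\quad\text{and}\quad
(kR)^{4\kappa}r^{-3\beta\kappa}\le n^{14b\kappa}\le n^{1/10},
$$
we obtain \eqref{W goal}. \qed

\section{The minor has few small singular values}\label{s minor}

Fix $I\subset[n]$ with $|I|=m\le\kappa n/4$, and set
$$
B=H_{I^c\times I^c},\qquad h=m+\log n,\qquad\sigma=h/\sqrt n .
$$
We expect $B$ to have $O(h)$ singular values below $\sigma$. The two quantities that we need to control are
$$
\RR=\frac{\det(B^*B+\sigma^2)}{\det(B^*B+\tau^2)}
\qquad\text{and}\qquad
\Lambda=1+\frac{\Phi(B/\sigma)}h .
$$
Let $\GG_I$ be the event that every unit vector supported on $I^c$ and orthogonal to all but at most $c_0n/2$ columns of $B$ is spread. This event is determined by $B$, and it follows from the conclusion of Lemma~\ref{spread}.

\subsection{The ratio of determinants}

\begin{proposition}[Overcrowding]\label{ratio}
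We have $\E\RR^2\one_{\GG_I}\le C^h$.
\end{proposition}

\begin{proof}
Let $\nu_1\le\nu_2\le\cdots$ be the eigenvalues of $B^*B+\tau^2$. Let $k_0$ be a large constant, and let $k_1=\lfloor c_3n\rfloor$ with a small constant $c_3\le c_0/6$. We first show that
\begin{equation}\label{nu}
\E\big(\nu_{3k}^{-k^{3/2}}\one_{\GG_I}\big)\le(C_3n/k^2)^{k^{3/2}},\qquad k_0\le k\le k_1 .
\end{equation}

Delete $2k$ fixed columns of $B$. Let $W$ be the Gram matrix of the vectors $(B_j,\tau e_j)$, where $B_j$ runs over the remaining columns. By interlacing, the $k$ smallest eigenvalues of $W$ are at most $\nu_{3k}$. The sum of the principal $k\times k$ minors of $W^{-1}$ is the $k$-th elementary symmetric function of its eigenvalues. Hence
\begin{equation}\label{minors}
\nu_{3k}^{-k}\le\sum_{|J|=k}\det\big((W^{-1})_{J\times J}\big)=\sum_{|J|=k}\ \prod_{j\in J}d_{J,j}^{-2}.
\end{equation}
Here $d_{J,j}$ is the distance from the $j$-th vector to the span of its {\em predecessors}, by which we mean the remaining vectors whose index is outside $J$ or smaller than $j$. The equality is Jacobi's identity for complementary minors.

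Fix $J$. For $j\in J$, choose a $k$-dimensional space $E_j$ of vectors that are supported on $I^c\setminus J$ and orthogonal to the predecessors of $B_j$. This is possible because we dropped $k$ rows and at least $2k$ columns. We choose $E_j$ as a function of the entries of these predecessors in the rows $I^c\setminus J$. So $E_j$ is independent of the entries of $B_j$ in these rows. On $\GG_I$ it is spread. Also,
$$
d_{J,j}\ge\max(\tau,\|\pi_{E_j}B_j\|_2)=:D_j .
$$
Condition on the entries that determine $E_j$, and suppose that $E_j$ is spread. Lemma~\ref{proj} gives $\P\{D_j\le r\sqrt k\}\le(Cr)^k$ for $r\ge\sqrt{k/n}$. With $q=\sqrt k\le k/4$, integrating this bound yields
$$
\E(D_j/\sqrt k)^{-2q}\le C^q+n^{2(b+1)q}(Ck/n)^{k/2}\le C^q+1 .
$$
To check the last step, note that $(Ck/n)^{k/2}$ is at most $n^{-k/5}$ if $k\le\sqrt n$, and at most $e^{-k}$ if $k\le k_1$. By successive conditioning, each product in \eqref{minors}, multiplied by $\one_{\GG_I}$, has $L^q$ norm at most $(C/k)^k$. There are at most $(en/k)^k$ products, so the triangle inequality in $L^q$ proves \eqref{nu}.

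Put $X_k=\max(1,k^2/(C_3n\nu_{3k}))$. By \eqref{nu}, $\E X_k^{k^{3/2}}\one_{\GG_I}\le2$. We have $\RR\le\prod_j(1+\sigma^2/\nu_j)$, and the factors with $j<3k_0$ contribute at most $n^C$. For $j\ge3k_0$, let $k=\min(\lfloor j/3\rfloor,k_1)$. Then $k\ge cj$, and
$$
1+\sigma^2/\nu_j\le X_k(1+Ch^2/j^2).
$$
Since $\prod_{j\ge1}(1+Ch^2/j^2)\le e^{C'h}$ and $n\le e^h$, we get
$$
\RR^2\le C^hX_{k_1}^{2n}\prod_{k_0\le k<k_1}X_k^6 .
$$
For large $k_0$ and $n$ we have $2nk_1^{-3/2}+6\sum_{k\ge k_0}k^{-3/2}\le1$. H\"older's inequality completes the proof.
\end{proof}

\subsection{The diagonal of the regularized inverse}

Bounding $\sum_j|G_{jj}|$ by the nuclear norm would lose a factor $\log(n/h)$. The next lemma avoids this loss.

\begin{lemma}[Diagonal sum]\label{diag}
Let $u\ge Ch$. With probability at least $1-e^{-cu}$, we have $\sum_j|G(B/\sigma)_{jj}|\le3u$.
\end{lemma}

\begin{proof}
For $s>0$, put $g_s=G(B/s)/s=B^*(BB^*+s^2)^{-1}$. Let $s$ run over $\sigma,2\sigma,4\sigma,\dots$ up to the first value that is at least $\sqrt n$.

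Fix $s$ and $j$. Let $B'$ be $B$ without its $j$-th row and column, let $Y^*$ be the $j$-th row without its diagonal entry, and let $P'=P(B'/s)$. The vector $Y$ is independent of $B'$. By Lemma~\ref{HW} and a union bound, with probability at least $1-e^{-cu}$ the following holds for all $s$ and $j$:
$$
\text{if }\tr P'\ge u/2,\text{ then }Y^*P'Y\ge c\tr P' .
$$

Assume this, and let $s_*$ be the first value with $\tr P(B/s_*)\ge u$ or $s_*\ge\sqrt n$. In the first case, Lemma~\ref{schur} gives $\tr P'\ge\frac12\tr P(B/s_*)$ for all $j$, and then
$$
\sum_j|(g_{s_*})_{jj}|^2\le C\sum_j\frac{P(B/s_*)_{jj}}{\tr P(B/s_*)}=C .
$$
In the second case, $\|g_{s_*}\|\le n^{-1/2}$. In both cases, $\sum_j|(g_{s_*})_{jj}|\le C\sqrt n$.

For each earlier value $s$, the singular values $s_j$ of $B$ satisfy
$$
\|g_s-g_{2s}\|_*=\sum_j\frac{3s^2s_j}{(s_j^2+s^2)(s_j^2+4s^2)}\le\frac{\tr P(B/s)}s\le\frac us .
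$$
Summing, we get $\sum_j|(g_\sigma)_{jj}|\le2u/\sigma+C\sqrt n$. It remains to multiply by $\sigma=h/\sqrt n$.
\end{proof}

\begin{corollary}[Total cost of the minor]\label{cost}
We have $\E\Lambda^{6m}\RR\one_{\GG_I}\le C^h$.
\end{corollary}

\begin{proof}
Since $\tau\le\sigma/2$ and $\log x\ge1-1/x$, we have $\tr P(B/\sigma)\le2\log\RR$. So Proposition~\ref{ratio} and Lemma~\ref{diag} give $\P\{\Lambda>\ell\text{ and }\GG_I\}\le2e^{-c\ell h}$ for $\ell\ge C$. Hence $\E\Lambda^{12h}\one_{\GG_I}\le C^h$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{A Gaussian substitute for a net}\label{s sampling}

The following lemma is deterministic. Its point is that the measure $\gamma$ does not depend on $V$ or $x$. For an $n\times n$ matrix $T$ with $T_{I^c\times I^c}=B/\sigma$, put
$$
\JJ(T)=\frac{\det(1+T^*T)}{\det(1+B^*B/\sigma^2)} .
$$

\begin{lemma}[Sampling]\label{sampling}
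Let $T$ be as above, $u\in\C^n$ and $r>0$. There is a probability measure $\gamma$ on $\C^n$, determined by $T$, $u$ and $r$, with the following property. Let $V$ be a matrix that vanishes outside the rows indexed by $I$, and let $L\ge1$ satisfy
$$
\tr P(T)+\tr\big(VP(T)V^*\big)+m\le L^2h .
$$
Suppose that $\|(T+V)x-u\|_2$, $\|x_I\|_2$ and $(\tau/\sigma)\|x\|_2$ are all at most $r$. Then
$$
\gamma\big\{z:\ \|z-x\|_2\le2Lr,\ \|((T+V)z-u)_I\|_2\le3Lr\big\}\ge\frac{e^{-4h}}{\RR\,\JJ(T)} .
$$
\end{lemma}

\begin{proof}
Let $\gamma$ have density proportional to $\exp(-hq(z)/r^2)$, where
$$
q(z)=\|(Tz-u)_{I^c}\|_2^2+\|z_I\|_2^2+(\tau/\sigma)^2\|z_{I^c}\|_2^2 .
$$
Write $q(z)=(z-z_0)^*Q(z-z_0)+\min q$. Then $Q\le1+T^*T$. Since $z^*Qz\ge\|z_I\|_2^2$, the Schur complement of $Q_{I^c\times I^c}=(B^*B+\tau^2)/\sigma^2$ in $Q$ is at least the identity. Therefore
$$
\frac{\det Q}{\det(1+T^*T)}\ge\frac1{\RR\,\JJ(T)} .
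$$

Let $\gamma_0$ and $\gamma_1$ be the centered complex Gaussian measures with covariances $(r^2/h)Q^{-1}$ and $(r^2/h)P(T)$. Comparing densities, we see that $\gamma_0\ge\gamma_1/(\RR\JJ(T))$. Consider the symmetric set
$$
S=\{y:\ \|y\|_2^2+\|Vy\|_2^2+\|(Ty)_I\|_2^2\le2L^2r^2\}.
$$
Since $TP(T)T^*\le1$, the quadratic form that defines $S$ has $\gamma_1$-mean at most $L^2r^2$. So $\gamma_1(S)\ge1/2$.

The matrix $V$ vanishes on the rows $I^c$, so $(x-z_0)^*Q(x-z_0)\le q(x)\le3r^2$. Pairing $y$ with $-y$ in $S$ and using $\cosh\ge1$, we get
$$
\gamma(x+S)\ge e^{-3h}\gamma_0(S)\ge\frac{e^{-3h}}{2\RR\,\JJ(T)} .
$$
By the triangle inequality, $x+S$ is contained in the set in the statement.
\end{proof}

\section{Proof of Theorem~\ref{thm centered} for centered entries}\label{s centered}

Put $K_1=\max(K_0,3M/\sqrt\kappa)$. Call a pair $(i,j)$, $i\ne j$, {\em large} if $\max(|H_{ij}|,|H_{ji}|)>K_1$. On $\BB$, all rows and columns have norm at most $M\sqrt n$. So for each $i$, there are at most $\kappa n/4$ large pairs $(i,j)$.

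Let $n^{-a-1}\le\eta\le1$, so that $\tau/\sigma\le\eta$. Let $\EE_I$ be the event that $\BB$ and $\GG_I$ hold, and that some unstructured $v\in\VV$ has $\|v_I\|_2\le\eta\sqrt\e$.

\begin{proposition}[A fixed gap]\label{gap}
We have $\P(\EE_I)\le C^h\eta^{\beta m}$.
\end{proposition}

Let us first deduce the theorem. Take $\eta=t\e^{1/\beta}$. By Lemma~\ref{spread} and Theorem~\ref{structure}, the probability in \eqref{goal} is at most
$$
2e^{-cn}+\sum_{|I|=m}\P(\EE_I)\le2e^{-cn}+(e/\e)^m\,C^{m+\log n}\,t^{\beta m}\e^m .
$$
This proves \eqref{goal} and Theorem~\ref{thm centered}. It remains to prove Proposition~\ref{gap}.

\subsection{Step 1: rescaling and conditioning}

Let $\Delta$ be the diagonal matrix with entries $\sqrt{h/n}$ on $I$ and $1$ on $I^c$. Put
$$
\widehat H=\sigma^{-1}\Delta H\Delta=
\begin{pmatrix}B/\sigma&H_{I^c\times I}/\sqrt h\\H_{I\times I^c}/\sqrt h&H_{I\times I}/\sqrt n\end{pmatrix},
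\qquad u=\sigma^{-1}\Delta w .
$$
Let the $\sigma$-algebra $\FF$ record $B$, $H_{I\times I}$, and the positions and values of the large pairs in $I\times I^c$. Decompose
$$
\widehat H=T+U+V,\qquad T=\E(\widehat H\mid\FF),
$$
where $U$ is supported on $I^c\times I$ and $V$ on $I\times I^c$. Given $\FF$, the pairs $(V_{ij},U_{ji})$ are independent and centered, and their entries are bounded by $2K_1/\sqrt h$.

From now on $P$, $\tilde P$ and $G$ refer to $T$. By Lemma~\ref{schur}, every principal submatrix $T'$ of $T$ that contains $B/\sigma$ satisfies
\begin{equation}\label{Phi}
\Phi(T')\le\Phi(B/\sigma)+8m\le8\Lambda h .
\end{equation}
In Steps 2--4 we condition on $\FF$. We may assume that each $i\in I$ lies in at most $\kappa n/4$ of the recorded large pairs, since otherwise $\EE_I$ fails.

\subsection{Step 2: the error terms}

Split $I^c$ into $N_0=\lceil8/\kappa\rceil$ fixed blocks $J_k$ of size at most $\kappa n/4$. Let $U_k$ keep only the rows of $U$ in $J_k$, and let $V_k$ keep only the columns of $V$ in $J_k$. Define
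$$
L_{kl}=\|\tilde P^{1/2}U_l\|+\|V_kP^{1/2}\|+\|V_kGU_l\| .
$$
This variable depends only on the pairs in $I\times(J_k\cup J_l)$.

\begin{lemma}[Tails of the error terms]\label{tails}
For $\ell\ge\ell_0:=C_4\Lambda$, we have $\P\{L_{kl}>\ell\mid\FF\}\le e^{-c\ell h}$.
\end{lemma}

\begin{proof}
Fix unit vectors $\zeta,\zeta'$ supported on $I$, and put $X=\sqrt h\,U_l\zeta$ and $Y=\sqrt h\,V_k^*\zeta'$. The pairs $(X_j,Y_j)$ are independent. By Hoeffding's lemma, $\E\exp(\re\langle X,y\rangle)\le\exp(C\|y\|_2^2)$ for all $y$. If $\|Q\|\le1$ and $g$ is standard Gaussian in $\C^n=\R^{2n}$, it follows for small $c$ that
\begin{equation}\label{mgf}
\E e^{c\|QX\|_2^2}=\E e^{\sqrt{2c}\,\re\langle QX,g\rangle}\le\E e^{2cC\|Q^*g\|_2^2}\le e^{\|Q\|_\HS^2}.
\end{equation}
The same bounds hold for $Y$. This controls $\|\tilde P^{1/2}X\|_2^2$ and $\|P^{1/2}Y\|_2^2$.

We split $Y^*GX$ into its diagonal and off-diagonal parts. By \eqref{mgf}, $\E e^{c|X_jY_j|}\le e$. Since $|G_{jj}|\le1$, independence and Jensen's inequality give
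$$
\E\exp\Big(c\sum_j|G_{jj}X_jY_j|\Big)\le e^{\Phi(T)}.
$$
The off-diagonal part is $Z=4\E_S\,Y_S^*GX_{S^c}$, where $S$ is a uniform random subset of $[n]$. For each $S$, the vectors $Y_S$ and $X_{S^c}$ are independent. So for $|\omega|=1$ and small $c'$, Jensen's inequality, \eqref{mgf} and \eqref{PG} give
$$
\E e^{c'\re(\omega Z)}\le\max_S\E e^{c\|GX_{S^c}\|_2^2}\le e^{\Phi(T)} .
$$

By \eqref{Phi} and Markov's inequality, each of $\|\tilde P^{1/2}U_l\zeta\|_2^2$, $\|P^{1/2}V_k^*\zeta'\|_2^2$ and $|\langle V_kGU_l\zeta,\zeta'\rangle|$ exceeds $s$ with probability at most $C\exp(8\Lambda h-csh)$. A union bound over $\zeta,\zeta'$ in a $1/4$-net of size $9^{2m}$ completes the proof.
\end{proof}

Let $\ell$ run over $\ell_0,2\ell_0,4\ell_0,\dots$. We cover the probability space by the events
$$
\mathcal A\cap\Big\{\max_{k',l'}L_{k'l'}\le\ell\Big\}.
$$
For $\ell>\ell_0$, here $\mathcal A$ is one of the $N_0^2$ events $\{L_{kl}>\ell/2\}$. For $\ell=\ell_0$, it is the sure event, and we put $k=l=1$. Fix one event of this cover, and let $\EE$ be its intersection with $\EE_I$.

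\subsection{Step 3: removing the random columns}

Assume that $\EE$ holds, and let $v$ be the corresponding unstructured vector. The vector $y=\Delta^{-1}v$ satisfies
$$
\|y_I\|_2\le\eta,\qquad\|y-v\|_2\le\eta,\qquad\|\widehat Hy-u\|_2\le\eta .
$$
Put $x=y+GUy$. Since $TG=1-\tilde P$, we have
$$
(T+V)x-u=(\widehat Hy-u)-\tilde PUy+VGUy .
$$
Note that $Uy=Uy_I$. By \eqref{PG}, each of $\|GU\|$, $\|\tilde PU\|$, $\|VGU\|$ and $\|VP^{1/2}\|$ is at most $N_0^2\ell$. So $\|x-v\|_2\le C\ell\eta$, and the hypotheses of Lemma~\ref{sampling} hold with $r=C\ell\eta$ and $L=C\ell$. For the trace condition, we used \eqref{Phi} and the fact that $V$ has rank at most $m$.

The measure $\gamma$ of that lemma is determined by $\FF$ and $\ell$. Let $\rho=C\ell^2\eta$ with a large $C$, and let $\mathcal U$ be the set of points within distance $\rho$ of an unstructured vector. We have shown that on $\EE$,
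$$
\gamma\big\{z\in\mathcal U:\ \|((T+V)z-u)_I\|_2\le\rho\big\}\ge\frac{e^{-4h}}{\RR\,\JJ(T)} .
$$
Markov's inequality and Fubini's theorem now give
\begin{equation}\label{fubini}
\P(\EE\mid\FF)\le e^{4h}\,\RR\,\JJ(T)\,\sup_{z\in\mathcal U}\P\big\{\mathcal A\text{ and }\|((T+V)z-u)_I\|_2\le\rho\ \big|\ \FF\big\}.
\end{equation}

\subsection{Step 4: the small ball probability}

Fix $z\in\mathcal U$. Condition also on the pairs in $I\times(J_k\cup J_l)$, which determine $\mathcal A$. The variables $Z_i=\sqrt h\,((T+V)z-u)_i$, $i\in I$, are then independent. Up to an additive constant, $Z_i$ equals $\sum_{j\in J(i)}H_{ij}z_j$, where $J(i)$ consists of the $j\notin I\cup J_k\cup J_l$ such that $(i,j)$ is not large.

We excluded four sets of size at most $\kappa n/4$, so $(i,J(i))$ is admissible. The conditioned entries satisfy \eqref{cf}. With $\rho'=\rho\sqrt{h/m}$, inequality \eqref{esseen2} and Lemma~\ref{integral} give $\LL(Z_i,\rho')\le C(\rho')^\beta$. This bound is trivial if $\rho'>1$. By Lemma~\ref{tensor} and the inequality $(h/m)^m\le e^h$, the supremum in \eqref{fubini} is at most
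$$
C^h\ell^{4m}\eta^{\beta m}\,\P(\mathcal A\mid\FF).
$$
We sum over the cover, using Lemma~\ref{tails} and the bound $\sum_{s\ge1}2^{4sm}e^{-c2^sh}\le C^h$. The result is
\begin{equation}\label{conditional}
\P(\EE_I\mid\FF)\le C^h\eta^{\beta m}\Lambda^{4m}\RR\,\JJ(T)\,\one_{\GG_I}.
\end{equation}

\subsection{Step 5: averaging the determinant}

This is the step that needs centered entries.

\begin{lemma}[Cost of the added rows and columns]\label{jacobian}
We have $\E(\JJ(T)\mid B)\le(C\Lambda^2)^m$.
\end{lemma}

\begin{proof}
Consider the off-diagonal pairs $(T_{ij},T_{ji})$ with $i\in I$. Each is a function of $(H_{ij},H_{ji})$. So they are independent of each other and of $B$. Their entries are centered, and have fourth moments at most $K/h^2$ by Jensen's inequality.

Build $T$ from $B/\sigma$ by adding the indices of $I$ one at a time. Condition on the current matrix $T'$, and let $x,y,z$ be the next border, as in Lemma~\ref{schur}. Then $|z|\le M$. For every fixed matrix $Q$,
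$$
\E|y^*Qx|^2\le\frac C{h^2}\Big[\Big(\sum_j|Q_{jj}|\Big)^2+\|Q\|_\HS^2\Big].
$$
Indeed, the diagonal part is bounded by the triangle inequality in $L^2$, and off-diagonal terms with different index sets $\{j,j'\}$ are orthogonal. The same bound holds for $x^*Qx$ and $y^*Qy$. If $Q$ is $P(T')$, $\tilde P(T')$ or $G(T')$, the right side is at most $C\Lambda^2$ by \eqref{PG} and \eqref{Phi}. By Lemma~\ref{schur} and the Cauchy--Schwarz inequality, the determinant is multiplied by a factor whose conditional mean is at most $C\Lambda^2$.
\end{proof}

Taking expectations in \eqref{conditional} and using Lemma~\ref{jacobian} and Corollary~\ref{cost}, we obtain
$$
\P(\EE_I)\le C^h\eta^{\beta m}\,\E\Lambda^{6m}\RR\one_{\GG_I}\le(C')^h\eta^{\beta m}.
$$
Proposition~\ref{gap} is proved. \qed

\section{Proof of Theorem~\ref{thm general} for general entries}\label{s general}

Fix $I$ with $|I|=m\le\kappa n/4$, and put $\eta=t\e$. In this section, $\EE_I$ is the event that $\BB$ and the conclusions of Lemma~\ref{spread} and Theorem~\ref{structure} hold, and that some $v\in\VV$ has $\|v_I\|_2\le\delta$. As before, \eqref{goal} follows from a union bound once we show that
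\begin{equation}\label{general goal}
\P(\EE_I)\le C^h\eta^m .
\end{equation}

\subsection{Proof of part (i)}

We repeat the sampling argument, but control the error terms by the operator norm. Let $T$ equal $B/\sigma$ on $I^c\times I^c$ and vanish elsewhere, so that $\JJ(T)=1$. Let $V$ equal $H/(M\sqrt n)$ on $I\times I^c$ and vanish elsewhere. Put $u=w_{I^c}/\sigma+w_I/(M\sqrt n)$.

On $\EE_I$, the vector $x=v_{I^c}$ satisfies $\|Hx-w\|_2\le2M\sqrt n\,\delta$, because $\tau\le\sqrt n\,\delta$. Also $\|V\|\le1$. So Lemma~\ref{sampling} applies with $r=2Mn\delta/h$ and $L=\sqrt{3\Lambda}$, and its measure $\gamma$ is determined by $B$. Since $r\sqrt{n/m}\le2M\eta$, the lemma yields a set of $\gamma$-measure at least $e^{-4h}/\RR$ whose points satisfy
$$
\|z-v\|_2\le\rho,\qquad\|(Hz_{I^c}-w)_I\|_2\le\rho\sqrt m,\qquad\text{where }\rho=CL\eta .
$$

The pairs $(i,I^c)$, $i\in I$, are admissible. Fix $z$ within distance $\rho$ of an unstructured vector. By \eqref{esseen2} and Lemmas \ref{integral} and \ref{tensor}, the second inequality has probability at most $(C\rho)^m$ given $B$. As in \eqref{fubini}, we get $\P(\EE_I\mid B)\le C^h\eta^m\Lambda^{m/2}\RR\one_{\GG_I}$. Corollary~\ref{cost} gives \eqref{general goal}. \qed

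\subsection{Proof of part (ii)}

Here we use the randomness of several columns at once, as in \cite{RVrect}. This argument needs only Lemmas \ref{spread} and \ref{proj}. We have $\sqrt{(\log n)/n}\le\eta\le1/e$ and $m\ge\sqrt n$. Put
$$
k=\Big\lceil\frac m{\log(1/\eta)}\Big\rceil,\qquad\delta_0=\frac{\eta\sqrt{mk}}n .
$$
Then $k\le m$, $\eta^{-k}\le e^{2m}$, $n/k\le\eta^{-2}$ and $\delta_0\ge\max(\delta,\eta^3)$.

On $\EE_I$, the vector $v$ has a set $J\subset I^c$ of $k$ typical coordinates. For each $J$, fix a $\delta_0$-net in the set of vectors of norm at most $1$ that are typical on $J$ and vanish elsewhere. The number of pairs $(J,z)$ with $z$ in the net is at most $(en/k)^k(C/\delta_0)^{2k}\le(C')^m$.

Given $J$, choose an $m$-dimensional space $E$ of vectors that are supported on $J^c$ and orthogonal to the columns of $H$ outside $I\cup J$. It can be chosen as a function of $H_{J^c\times J^c}$. On $\EE_I$ it is spread, since $m+k\le c_0n$. If $z$ is a net point with $\|z-v_J\|_2\le\delta_0$, then
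$$
\|\pi_E(Hz-w)\|_2\le\tau+\|Hv_I\|_2+\|H(z-v_J)\|_2\le C\sqrt n\,\delta_0\le C'\eta\sqrt m\,\|z\|_2 .
$$
In the last step we used $\|z\|_2\ge c_0\sqrt{k/n}$. Moreover,
$$
\sqrt{\frac mn}\,\frac{\|z\|_\infty}{\|z\|_2}\le C\sqrt{\frac m{nk}}\le C\sqrt{\frac{\log n}n}\le C\eta .
$$
Fix $(J,z)$ and condition on $H_{J^c\times J^c}$. If $E$ is spread, Lemma~\ref{proj} shows that the bound on $\|\pi_E(Hz-w)\|_2$ has probability at most $(C\eta)^m$. A union bound over $(J,z)$ gives \eqref{general goal}. \qed

\section{Optimality}\label{s optimal}

The next standard computation applies to any given eigenvector of the GOE ($\beta=1$) or the GUE ($\beta=2$).

\begin{proposition}[Uniform vectors]
Let $v$ be uniform on the unit sphere of $\R^n$ if $\beta=1$, and of $\C^n$ if $\beta=2$. Then for $m\le n/2$ and $0<t\le1$,
$$
\E\min_{|I|=m}\|v_I\|_2^2\le C\e^{1+2/\beta}
\quad\text{and}\quad
\P\Big\{\min_{|I|=m}\|v_I\|_2\le t\e^{1/2+1/\beta}\Big\}\ge(ct)^{\beta m}.
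$$
\end{proposition}

\begin{proof}
Write $v=g/\|g\|_2$ with $g$ standard Gaussian. Take $m$ disjoint groups of $\lfloor n/(2m)\rfloor$ coordinates, and let $Y_l$ be the smallest $|g_j|$ in the $l$-th group. We have $\P\{|g_j|>s\}\le\exp(-cs^\beta)$ for all $s>0$. Hence $\P\{Y_l>s\e^{1/\beta}\}\le\exp(-c's^\beta)$.

It follows that $\E\sum_lY_l^2\le Cm\e^{2/\beta}$. This gives the first bound, because $\|g\|_2$ is independent of $v$. For the second, require that $Y_l\le ct\e^{1/\beta}$ for all $l$, and that the ungrouped coordinates have norm at least $c\sqrt n$. These $m+1$ events are independent. Each of the first $m$ has probability at least $c''t^\beta$, and the last has probability at least $1/2$ for small $c$.
\end{proof}

\end{document}
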